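\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\frR}{\mathfrak{R}}
\newcommand{\FPT}{\textsf{FPT}}
\newcommand{\MDP}{\textsc{Maximum Disjoint Paths}}

\title{Routing some of many pairs:\\ an \FPT-approximation for Maximum Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be an undirected graph on $n$ vertices and let $\D$ be an arbitrarily large set of pairs of its vertices. We write $\nu(G,\D)$ for the maximum number of pairs of $\D$ that can be joined by vertex-disjoint paths. Deciding whether $\nu(G,\D)\geq k$ is \textsf{W}[1]-hard when parameterized by $k$. Marx and Wollan [SODA 2015] gave an \FPT-approximation when the graph formed by $\D$ has no large induced matching, and their classification left the general case open. We settle it with a deterministic algorithm that, in time $f(k)\cdot n^{\Oh(1)}$, either joins $k$ pairs by disjoint paths or reports that $\nu(G,\D)<328k^3$. The same holds for edge-disjoint paths. If the running time may also depend on the treewidth of $G$, the bound improves to $2k^2$.
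\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Routing problems ask for disjoint paths between prescribed vertices of a graph. An \emph{instance} is a pair $(G,\D)$, where $G$ is an undirected graph and $\D$ is a set of two-element subsets of $V(G)$, called \emph{demands}. A path is \emph{valid} if its two ends form a demand, and $\nu(G,\D)$ is the maximum number of pairwise vertex-disjoint valid paths. We study the following problem.

\begin{center}
\fbox{\begin{minipage}{13.2cm}
\MDP\\
\textbf{Input:} An instance $(G,\D)$ and a positive integer $k$.\\
\textbf{Objective:} Find $k$ pairwise vertex-disjoint valid paths, if they exist.
\end{minipage}}
\end{center}

When $|\D|=k$, this is the \textsc{Disjoint Paths} problem. Robertson and Seymour~\cite{RS13} proved that it is \emph{fixed-parameter tractable} (\FPT), that is, solvable in time $f(k)\cdot n^{\Oh(1)}$; see~\cite{KPS,CGKTW} for recent improvements. When $\D$ is large, one must also decide \emph{which} demands to route. Trying all choices takes time $f(k)\cdot |\D|^k\cdot n^{\Oh(1)}$, and the problem is \textsf{W}[1]-hard when parameterized by $k$~\cite{MW}.

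Polynomial-time approximation has been studied at length. An $\Oh(\sqrt n)$-approximation is known for vertex-disjoint paths~\cite{KS} and for edge-disjoint paths~\cite{CKS}, but it says nothing when the optimum is below $\sqrt n$. In planar graphs one can route $\Omega(\nu^{1/19}/{\sf polylog}(n))$ demands~\cite{CKL}. A polylogarithmic ratio is possible if every edge may be used twice~\cite{CL}. For truly disjoint paths, a ratio of $2^{\Oh(\log^{1-\varepsilon}n)}$ is ruled out under standard assumptions, even in grids~\cite{CKN}.

It is therefore natural to combine the two approaches. An \emph{\FPT-approximation} is an algorithm that runs in time $f(k)\cdot n^{\Oh(1)}$ and either finds $k$ disjoint valid paths or reports that $\nu(G,\D)<g(k)$, for some computable functions $f$ and $g$. Marx and Wollan~\cite{MW} classified the problem according to the hereditary class from which the graph formed by $\D$ is drawn. If the class excludes some matching, then the valid paths have the Erd\H{o}s-P\'osa property, and they derived an \FPT-approximation. If the class contains all matchings, as it does for the unrestricted problem, then the Erd\H{o}s-P\'osa property fails. For example, place many pairwise crossing demands on the perimeter of a grid. Only one of them can be routed, although no small vertex set meets all valid paths. Examples of this kind also defeat the flow relaxation~\cite{GVY}.

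The existence of an \FPT-approximation in this last case is left open by~\cite{MW} and, as far as we know, has remained open. Later work obtained algorithms for structural parameters of $G$~\cite{EMPR,FMS,LV}, and showed that constant-factor approximation is \textsf{W}[1]-hard in acyclic digraphs~\cite{W}.

\paragraph{Our results.}
We give an \FPT-approximation for all graphs and all sets of demands, with $g$ a polynomial.

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm that, given an instance $(G,\D)$ and an integer $k\geq1$, runs in time $f(k)\cdot n^{\Oh(1)}$ and either outputs $k$ pairwise vertex-disjoint valid paths or correctly reports that $\nu(G,\D)<328k^3$.
\end{theorem}

Thus $\Omega(\nu^{1/3})$ demands can be routed in \FPT-time parameterized by the optimum $\nu$. One ingredient is the next theorem, whose guarantee does not depend on the width.

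\begin{theorem}\label{thm:tw}
There are a computable function $f$ and a deterministic algorithm that, given an instance $(G,\D)$, a tree decomposition of $G$ of width $w$, and an integer $k\geq1$, runs in time $f(k,w)\cdot n^{\Oh(1)}$ and either outputs $k$ pairwise vertex-disjoint valid paths or correctly reports that $\nu(G,\D)<2k^2$.
\end{theorem}

Section~\ref{sec:variants} derives the edge-disjoint version of Theorem~\ref{thm:main}, and a polynomial-time algorithm whose output grows with $\nu$, however small $\nu$ is compared to $n$. We do not claim that either exponent is optimal.

\paragraph{Our techniques.}
The central idea comes from the algorithm of Sau, Stamoulis, and Thilikos~\cite{SST2} for vertex deletion to a minor-closed class. They pack many subwalls into a large flat wall and count the outside vertices attached to them. Many attachments produce a grid-like minor that allows them to branch. Otherwise some subwall sees only a few apices, and it contains an irrelevant vertex.

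We apply this dichotomy with \emph{demands} in the role of attachments. Suppose that many subwalls contain an end of a demand, and that the other ends of these demands are distinct. Then $k$ of them can be routed (Lemma~\ref{lem:spread}), because paths can be led around an end lying deep in a grid. Otherwise there are a subwall and a small set $Z$ such that every demand with an end in the subwall has its other end in $Z$. We represent all the demands at a vertex $z\in Z$ by one new apex $z^*$ (Lemma~\ref{lem:quiet}). The irrelevant vertex of~\cite{SST2} is then irrelevant for every choice of demands at once. Large clique minors are treated by the same dichotomy.

Lemma~\ref{lem:spread} requires that no separation of order $\Oh(k)$ has many ends of demands on both sides. We arrange this using the decomposition of Cygan et al.~\cite{CKLPPSW} and color coding~\cite{AYZ}, at the cost of a factor $\Oh(k)$. Deleting irrelevant vertices then leads to a graph whose treewidth is bounded, but far larger than $k$. There we order the vertices along a tree decomposition. Every large solution contains a part that can be scanned with two intervals of this order, and such a part can be found by dynamic programming.

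Several steps adapt known arguments. Our types are a form of the folios of~\cite{RS13}, and our treatment of cliques follows Sections 5 and 6 of that paper. Irrelevant vertices that work for all surroundings of a wall appear in~\cite{BST}. The routing in Lemma~\ref{lem:strip} is in the style of Chuzhoy and Kim~\cite{CK}, and the first half of the proof of Lemma~\ref{lem:spread} is related to the rooted grid theorem of Marx, Seymour, and Wollan~\cite{MSW}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:flat} collects the results on flat walls. Section~\ref{sec:aux} develops the two sides of the dichotomy. Theorem~\ref{thm:tw} is proved in Section~\ref{sec:tw} and Theorem~\ref{thm:main} in Section~\ref{sec:general}. Section~\ref{sec:variants} treats variants, and Section~\ref{sec:conclusion} lists open questions.

\section{Definitions and preliminary results}\label{sec:prelim}

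\subsection{Restating the problem}

The ends of the demands are the \emph{terminals}, and the two ends of a demand are \emph{partners}. A terminal may have many partners. An induced subgraph $G'$ of $G$ inherits the demands with both ends in $G'$, and we write $\nu(G')$ when $\D$ is clear.

A \emph{linkage} is a set of pairwise vertex-disjoint paths, where one-vertex paths are allowed. Two linkages are \emph{equivalent} if their paths have the same sets of ends. A list of demands is \emph{routable} if some linkage has exactly these demands as the ends of its paths. By Proposition~\ref{prop:rs} below, it suffices to find a routable list of $k$ demands.

\paragraph{Some conventions.}
Graphs are finite and simple, and $n$ is the number of vertices of the input graph. An algorithm runs in \emph{\FPT-time in $p_1,\ldots,p_j$} if its running time is $f(p_1,\ldots,p_j)\cdot n^{\Oh(1)}$ for a computable function $f$. All functions $f_1,f_2,\ldots$ below are computable.

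\subsection{Preliminaries}

\paragraph{Sets and graphs.}
We write $[p,q]$ for the set of integers between $p$ and $q$, and $[p]$ for $[1,p]$. For $C\subseteq V(G)$, the set $N(C)$ consists of the vertices outside $C$ that have a neighbor in $C$. A vertex set is \emph{connected} if it induces a connected graph. A \emph{separation} of $G$ is a pair $(X,Y)$ with $X\cup Y=V(G)$ and no edge between $X\setminus Y$ and $Y\setminus X$. Its \emph{order} is $|X\cap Y|$.

A \emph{model} of $H$ in $G$ assigns disjoint connected \emph{branch sets} of $G$ to the vertices of $H$, so that adjacent vertices receive adjacent sets. If there is one, then $H$ is a \emph{minor} of $G$. The branch sets of a model of the $(\rho\times\rho)$-grid are called \emph{cells}. A cell is \emph{$k$-deep} if both of its coordinates lie in $[k+1,\rho-k]$.

\begin{proposition}[\cite{RS13}]\label{prop:rs}
Given $k$ pairs of vertices, one can find disjoint paths joining them, or decide that there are none, in \FPT-time in $k$. Given $t$, one can find a model of $K_t$, or decide that there is none, in \FPT-time in $t$.
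\end{proposition}

\paragraph{Fans.}
Let $Q\subseteq V(G)$ and let $\mathcal U$ be a family of disjoint connected sets, called \emph{gates}. A \emph{$(Q,\mathcal U)$-path} starts in $Q$ and meets the union of the gates exactly in its last vertex. A \emph{fan} is a set of disjoint $(Q,\mathcal U)$-paths that end in distinct gates. A \emph{cut} is a set $S$, consisting of gates and of vertices outside all gates, such that every $(Q,\mathcal U)$-path contains one of the vertices of $S$ or ends in one of the gates of $S$. Contracting each gate and applying Menger's theorem gives the following.

\begin{observation}\label{obs:menger}
A largest fan and a smallest cut have the same size, and both can be found in polynomial time.
\end{observation}

\paragraph{Types.}
Let $C\subseteq V(G)$, fix an enumeration $v_1,\ldots,v_b$ of $N(C)$, and let $\bar u=(u_1,\ldots,u_j)$ be a tuple of distinct vertices of $C$. Identify $[b+j]$ with $v_1,\ldots,v_b,u_1,\ldots,u_j$. A graph $\Pi$ on $[b+j]$ is \emph{realized} if $G$ has internally disjoint paths, one joining the ends of each edge of $\Pi$, whose internal vertices lie in $C\setminus\{u_1,\ldots,u_j\}$. The \emph{type} of $\bar u$ in $C$ consists of $j$ and the set of realized graphs. The number of possible types is bounded by a function of $b+j$. A type can be computed in \FPT-time in $b+j$, by Proposition~\ref{prop:rs} applied after replacing the shared ends of the paths by copies.

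\begin{observation}\label{obs:exchange}
Suppose that $\bar u$ and $\bar u'$ have the same type in $C$. Let $L$ be a linkage whose ends in $C$ are exactly the entries of $\bar u$. Then there is a linkage with the same pairs of ends as $L$, except that every $u_i$ is replaced by $u_i'$.
\end{observation}

\begin{proof}
The edges of $L$ with an end in $C$, split at the vertices of $N(C)$, form paths that realize some graph $\Pi$ for $\bar u$. Replace them by paths that realize $\Pi$ for $\bar u'$.
\end{proof}

\paragraph{Tree decompositions.}
We use tree decompositions with their standard meaning. Every edge of the tree defines a separation of the graph, whose two sides meet in the intersection of the two corresponding bags. This intersection is an \emph{adhesion set}. A set $T\subseteq V(G)$ is \emph{$(q,c)$-unbreakable} if every separation $(X,Y)$ of $G$ of order at most $c$ satisfies $|X\cap T|\leq q$ or $|Y\cap T|\leq q$. By Menger's theorem, any two subsets of such a set, each with more than $q$ elements, are joined by $c$ disjoint paths.

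\begin{proposition}[\cite{CKLPPSW}]\label{prop:unbreakable}
Given $G$ and $c\geq 1$, one can compute in \FPT-time in $c$ a tree decomposition of $G$ whose adhesion sets have size at most $c$ and whose bags are $(c,c)$-unbreakable in $G$.
\end{proposition}

\begin{proposition}[\cite{BH}]\label{prop:balanced}
A tree decomposition of width $w$ can be turned, in \FPT-time in $w$, into a rooted binary one of width at most $3w+2$ and depth $\Oh(\log n)$.
\end{proposition}

We also need the following standard consequence of perfect hashing.

\begin{proposition}[\cite{AYZ,NSS}]\label{prop:universal}
Given $n,r,\tau$, one can construct in \FPT-time in $r$ and $\tau$ a family of functions from $[n]$ to $[\tau]$ such that every function from a set of at most $r$ elements of $[n]$ to $[\tau]$ extends to a member of the family.
\end{proposition}

\section{Flat walls}\label{sec:flat}

We work in the framework of~\cite{SSTflat}, as presented in Sections 3 and 4 of~\cite{SST2}, where the complete definitions can be found. Flat walls are used only through the statements of this section.

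\subsection{Flatness pairs}

A \emph{flatness pair} $(W,\frR)$ of a graph $G$ consists of a wall $W$ and a certificate $\frR$. The certificate contains a separation $(X,Y)$ of $G$ such that $V(W)\subseteq Y$ and $X\cap Y$ lies on the perimeter of $W$ and includes its pegs. It also contains a \emph{rendition} of $G[Y]$. This is a partition of $G[Y]$ into edge-disjoint subgraphs, called \emph{flaps}, each attached at no more than three vertices, that are arranged without crossings in a disk with $X\cap Y$ on the boundary in the order of the perimeter. The graph $G[Y]$ is the \emph{compass}, and the \emph{height} of the pair is that of $W$. \emph{Regularity} is a condition on the position of $W$ in the rendition.

The first statement is a version of the Flat Wall Theorem~\cite{RS13,KTW}.

\begin{proposition}[{\cite{SSTflat}, see \cite[Section 3.3]{SST2}}]\label{prop:flat}
There are functions $f_1,f_2$ and an algorithm that, given a $K_t$-minor-free graph $G$ and an odd integer $r\geq3$, runs in \FPT-time in $t$ and $r$ and outputs one of the following:
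\begin{itemize}
\item a tree decomposition of $G$ of width at most $f_1(t)\cdot r$, or
\item a set $A$ of at most $f_2(t)$ vertices and a regular flatness pair of $G\setminus A$ of height $r$.
\end{itemize}
\end{proposition}

\begin{proposition}[{\cite{SST1,SSTflat}, see \cite[Sections 3.3 and 4.2]{SST2}}]\label{prop:packing}
There is a function $f_3$, with odd values, such that the following holds for all $z,k\geq1$ and odd $x\geq3$. Given a regular flatness pair of a graph $G$ of height $f_3(z,x,k)$, one can compute in \FPT-time in $z,x,k$ a grid model in $G$ and $z$ regular flatness pairs of $G$ of height $x$ such that
\begin{itemize}
\item every vertex of each of the $z$ compasses lies in a $k$-deep cell, and
\item no cell meets two of the compasses.
\end{itemize}
\end{proposition}

In the terminology of~\cite{SST2}, the cells are the internal bags of a canonical partition, and its $(k+2)$-internal bags are $k$-deep. The packing result of Section 4.2 of that paper provides $z$ subwalls whose influences lie in such bags, with no bag shared. They can be found by trying all subwalls. The required flatness pairs are their tilts, which are regular and have their compasses inside these influences.

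\subsection{Homogeneous walls}

Let $(W,\frR)$ be a flatness pair of $G\setminus A$. It is \emph{$d$-homogeneous} (with respect to all subsets of $A$) if, for every $\tilde A\subseteq A$, all internal bricks of $W$ see the same set of $d$-folios of flaps augmented by $\tilde A$. This property depends only on the wall, the rendition, and the subgraph of $G$ induced by $A$ and the compass.

\begin{observation}\label{obs:extend}
Let $G^+$ be obtained from $G$ by adding new vertices, and edges incident with them, so that no new vertex has a neighbor in the compass. Adding the new vertices to the side $X$ turns $(W,\frR)$ into a flatness pair of $G^+\setminus A$ with the same wall and compass. Regularity and $d$-homogeneity are preserved.
\end{observation}

The next statement combines the homogenization algorithm of~\cite[Section 3.4]{SST2} with the irrelevant wall theorem of~\cite[Section 4.1]{SST2}, the latter applied to $\mathcal F=\{H\}$ with deletion budget zero. See also~\cite{BST,SST1}.

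\begin{proposition}\label{prop:irrelevant}
For every graph $H$ and integer $a$ there are integers $d,x,x'$, computable from $H$ and $a$, with $x$ and $x'$ odd, such that the following holds for every graph $G$ and every set $A$ of at most $a$ vertices of $G$.
\begin{enumerate}
\item From a regular flatness pair of $G\setminus A$ of height $x$ one can compute, in \FPT-time in $H$ and $a$, a regular $d$-homogeneous flatness pair of $G\setminus A$ of height $x'$ whose compass is contained in the given one.
\item If $v$ is a central vertex of the wall of a regular $d$-homogeneous flatness pair of $G\setminus A$ of height $x'$, then $H$ is a minor of $G$ if and only if it is a minor of $G\setminus v$.
\end{enumerate}
\end{proposition}

\section{Auxiliary algorithmic and combinatorial results}\label{sec:aux}

Subsection~\ref{sec:irr} shows how to delete a vertex from a region whose terminals have few partners. Subsection~\ref{sec:routing} shows how to route $k$ demands when a grid contains many terminals with distinct partners.

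\subsection{Finding an irrelevant vertex}\label{sec:irr}

Let $C\subseteq V(G)$. A vertex $v\in C$ is \emph{$(C,\ell)$-irrelevant} in $G$ if every linkage of $G$ with at most $\ell$ paths and no end in $C$ is equivalent to a linkage of $G\setminus v$. The same vertex must work for all positions of the ends. In the presence of a clique minor, such a vertex is provided by the irrelevant vertex rule of Robertson and Seymour, applied to $G[C\cup N(C)]$ with roots $N(C)$.

\begin{proposition}[{\cite[Section 6]{RS13}}]\label{prop:clique}
There is a function $f_4$ such that, given a set $C\subseteq V(G)$ with $|N(C)|\leq b$ and a model of $K_{f_4(b)}$ in $G[C]$, one can find in \FPT-time in $b$ a vertex that is $(C,\ell)$-irrelevant for every $\ell$.
\end{proposition}

For flat walls we deduce the corresponding statement from Proposition~\ref{prop:irrelevant}.

\begin{lemma}\label{lem:flatirr}
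There are a function $f_5$, with odd values, and an algorithm as follows.\smallskip

\noindent{\tt Irrelevant-In-Wall}$(t,a,\ell,G,A,W,\frR)$\\
\textbf{Input:} A $K_t$-minor-free graph $G$, a set $A$ of at most $a$ vertices, an integer $\ell\geq1$, and a regular flatness pair $(W,\frR)$ of $G\setminus A$ of height $f_5(t,a,\ell)$, whose compass has vertex set $C$.\\
\textbf{Output:} A $(C,\ell)$-irrelevant vertex of $G$.\smallskip

\noindent The algorithm runs in \FPT-time in $t,a,\ell$.
\end{lemma}

\begin{proof}
Let $h=t+2\ell$ and let $H$ be the disjoint union of $\ell$ copies of $K_h$. Take $d,x,x'$ from Proposition~\ref{prop:irrelevant} and set $f_5(t,a,\ell)=x$. The algorithm computes the homogeneous pair of item 1 and outputs a central vertex $v$ of its wall.

Let $L$ be a linkage with at most $\ell$ paths and no end in $C$. Let $P_1,\ldots,P_\ell$ be the sets of ends of its paths, padded with empty sets. Construct $G^+$ from $G$ by adding, for each $i$, a clique $X_i$ on $h-|P_i|$ new vertices, all adjacent to all of $P_i$. The linkage $L$ shows that $H$ is a minor of $G^+$. By Observation~\ref{obs:extend} and item 2 of Proposition~\ref{prop:irrelevant}, $H$ is also a minor of $G^+\setminus v$. Thus $G^+\setminus v$ contains $\ell$ disjoint models of $K_h$.

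Consider one of them. At least $h-2\ell=t$ of its branch sets avoid $P_1\cup\cdots\cup P_\ell$. They are pairwise adjacent and $G$ is $K_t$-minor-free, so they all lie in a single $X_i$. Hence each of the $h$ branch sets meets $X_i\cup P_i$. This set has exactly $h$ vertices, so each branch set contains exactly one of them.

It follows that the $\ell$ models correspond to $\ell$ distinct indices, and that the model with index $i$ avoids $X_j\cup P_j$ for $j\neq i$. If $|P_i|=2$, then the two branch sets meeting $P_i$ lie in $G\setminus v$ and are adjacent. Their union therefore contains a path between the two vertices of $P_i$. These paths, together with the sets $P_i$ of size one, form a linkage of $G\setminus v$ equivalent to $L$.
\end{proof}

The regions that we shall encounter do contain terminals. Call a pair $(C,Z)$ of disjoint vertex sets of an instance $(G,\D)$ \emph{quiet} if every demand with an end in $C$ has its other end in $Z$. For such a pair, let $G_{C,Z}$ be obtained from $G$ by adding, for each $z\in Z$, a new vertex $z^*$ adjacent to the partners of $z$ in $C$.

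\begin{lemma}\label{lem:quiet}
Let $(C,Z)$ be quiet and let $v$ be $(C,\ell+|Z|)$-irrelevant in $G_{C,Z}$. Then
$\nu(G\setminus v)\geq\min\{\nu(G),\ell\}$.
\end{lemma}

\begin{proof}
Take $\min\{\nu(G),\ell\}$ disjoint valid paths. If one of them has an end in $C$, then its other end is some $z\in Z$, and we extend it from its end in $C$ to $z^*$. Distinct paths use distinct vertices $z^*$. Add each unused $z^*$ as a one-vertex path.

The result is a linkage of $G_{C,Z}$ with at most $\ell+|Z|$ paths and no end in $C$. Take an equivalent linkage avoiding $v$. Every vertex $z^*$ is an end of this linkage, and we remove all of them. A path from $z$ to $z^*$ becomes a path from $z$ to some partner of $z$. We are left with the original number of disjoint valid paths, now in $G\setminus v$.
\end{proof}

\subsection{Combinatorial results for routing}\label{sec:routing}

We first route inside a grid. The vertices $a_i$ in the next lemma may lie on its boundary.

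\begin{lemma}\label{lem:strip}
Let $a_1,b_1,\ldots,a_k,b_k$ be distinct vertices of a rectangular grid with at least $2k+1$ rows. Suppose that
\begin{enumerate}
\item the column of $a_i$ is to the left of the column of $b_i$, for every $i$,
\item no $b_i$ lies in the first $k$ or the last $k$ rows, and
\item the column indices of any two of these vertices differ by more than $k$, unless both vertices lie in the first column.
\end{enumerate}
Then there are disjoint paths joining $a_i$ to $b_i$ for all $i\in[k]$.
\end{lemma}

\begin{proof}
Call a column \emph{special} if it contains one of the given vertices. We build the paths from left to right. Between two consecutive special columns there are at least $k$ other columns. Let $j\leq k$. Inside this intermediate subgrid, any $j$ vertices of its first column can be linked to any $j$ vertices of its last column. Indeed, a set of fewer than $j$ vertices misses a column, the row of one starting vertex, and the row of one target vertex, so Menger's theorem applies. By planarity, the linkage preserves the top-to-bottom order.

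We may therefore prescribe the rows in which the paths under construction enter the next special column, as long as we keep their order. If that column contains some $a_i$, then at most $k-1$ paths are under construction. We let them cross the column in the topmost rows if $a_i$ is not in the first $k$ rows, and in the bottommost rows otherwise. The $i$-th path starts at $a_i$. If the column contains some $b_i$, we lead the $i$-th path into $b_i$, and let the others cross in the rows directly above and below it. Condition 2 leaves enough room for this.
\end{proof}

Demands $\{s_1,t_1\},\ldots,\{s_N,t_N\}$ are \emph{$k$-spread} in $G$ if $t_1,\ldots,t_N$ are pairwise distinct and $G$ has a grid model in which $s_1,\ldots,s_N$ lie in pairwise distinct $k$-deep cells. Nothing is assumed about the position of the $t_i$.

\begin{lemma}\label{lem:spread}
There is a function $f_6$ such that, if $f_6(k,q)$ demands are $k$-spread in $G$ and their terminals form a $(q,82k)$-unbreakable set of $G$, then $k$ of these demands are routable.
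\end{lemma}

\begin{proof}
Set
\[
m=41k,\qquad p=(q+5)m^m,\qquad f_6(k,q)=\big((2k+1)p\big)^2 .
\]
After exchanging rows and columns if necessary, the vertices $s_i$ occupy at least $(2k+1)p$ distinct columns of the square grid model. In particular, the grid has more than $m$ rows. Choose $p$ of the demands and number them so that $s_1,\ldots,s_p$ appear from left to right, in columns at distance at least $2k+1$ from each other. Partition the columns into consecutive \emph{slabs} $\Sigma_1,\ldots,\Sigma_p$ so that $\Sigma_i$ contains the column of $s_i$ and at least $k$ columns on each side of it. We identify a slab with the union of its cells, which is connected.

For an interval $I\subseteq[2,p-1]$, let $Q_I=\{t_i\mid i\in I\}$. The \emph{gates of $I$} are the slabs $\Sigma_i$ with $i\in I$, and the individual cells of the two columns immediately to the left and to the right of these slabs. Fans and cuts \emph{for $I$} refer to $Q_I$ and these gates.

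\smallskip
\noindent\emph{Finding a fan.} We claim that there is a fan of size $m$ for some interval. Suppose not. We define intervals $I_1\supseteq\cdots\supseteq I_{m+1}$, starting with $I_1=[2,p-1]$. By Observation~\ref{obs:menger}, there is a cut $S_j$ for $I_j$ with $|S_j|<m$. Take a longest run of consecutive slabs of $I_j$ that do not belong to $S_j$, and let $I_{j+1}$ index this run without its first and last slab. Then $|I_{j+1}|\geq|I_j|/m-3$, and the choice of $p$ gives $|I_{m+1}|>q$.

Let $U_j$ be the union of the gates of $I_j$. It consists of consecutive full columns and contains $U_{j+1}$. Every gate in $S_j$ is disjoint from $U_{j+1}$. Since $|S_{m+1}|<m$, we can choose
\begin{itemize}
\item an index $j\in[m]$ such that $U_j\setminus U_{j+1}$ contains none of the vertices that are elements of $S_{m+1}$, and
\item a row that contains none of these vertices, and none of the cells that are elements of $S_{m+1}$.
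\end{itemize}

By unbreakability, there are $82k=2m$ disjoint paths from $Q_{I_{m+1}}$ to $\{s_i\mid i\in I_{m+1}\}\subseteq U_j$. Stop each of them at its first vertex in $U_j$. One of the resulting paths, say $P$, contains no vertex that is an element of $S_j$ or of $S_{m+1}$. As $S_j$ is a cut for $I_j$, the path $P$ ends in a gate of $S_j$, and hence in a column of $U_j\setminus U_{j+1}$.

Continue $P$ inside this column to the chosen row, and then inside this row until it first reaches $U_{m+1}$. It arrives in a gate of $I_{m+1}$ that is a cell of the chosen row, and so does not belong to $S_{m+1}$. On its way it meets none of the vertices of $S_{m+1}$. This contradicts the fact that $S_{m+1}$ is a cut for $I_{m+1}$, and proves the claim.

\smallskip
\noindent\emph{Completing the paths.} Fix an interval $I$ and a fan of size $m$ for it. Discard the at most two paths that end in the first or the last slab of $I$. A remaining path that starts at $t_i$ \emph{owns} the slab $\Sigma_i$, and it also owns the gate in which it ends if this gate is a slab. Every slab has at most two owners. Two paths \emph{conflict} if they own equal or neighboring slabs, so each path conflicts with at most $12$ others. Hence we can keep $\lceil(41k-2)/13\rceil\geq3k$ paths without conflicts.

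Call a kept path starting at $t_i$ \emph{near} if it ends in $\Sigma_i$ or in a neighboring slab that is a gate. Otherwise call it \emph{left} or \emph{right}, according to whether it ends to the left or to the right of $s_i$. One of the three classes contains $k$ paths. If these are near, extend each of them to its $s_i$ inside the slabs that it owns.

By symmetry, it remains to treat $k$ left paths. Consider the rectangular grid formed by the columns of the gates of $I$. For a path starting at $t_i$, let $a_i$ be the cell in which it ends and let $b_i$ be the cell containing $s_i$. Conditions 1 and 2 of Lemma~\ref{lem:strip} hold. Condition 3 holds for the following reasons:
\begin{itemize}
\item Each $b_i$ is the only one of these $2k$ cells in its slab, and it is more than $k$ columns away from every column outside this slab.
\item Two cells $a_i,a_j$ that are not both in the first column are separated by a whole slab.
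\end{itemize}
The lemma gives $k$ disjoint paths of cells. The paths of the fan meet this rectangular grid only in their last vertices. Combining the two families, we obtain disjoint paths from $t_i$ to $s_i$ for $k$ indices $i$.
\end{proof}

\section{The bounded treewidth case}\label{sec:tw}

A dynamic program over a tree decomposition cannot afford to remember which terminals it has used, and it needs this information when it reaches their partners. We avoid the difficulty by choosing both ends of a demand at the same moment.

Fix a linear order on $V(G)$. A \emph{window} is a union of at most two disjoint intervals of this order. A list $p_1,\ldots,p_k$ of demands is \emph{narrow} if there are windows $\emptyset=I_0\subseteq I_1\subseteq\cdots\subseteq I_k$ such that $p_i\subseteq I_i\setminus I_{i-1}$ for all $i\in[k]$.

\begin{lemma}\label{lem:narrow}
Among any $2k^2$ pairwise disjoint demands, some $k$ can be arranged into a narrow list.
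\end{lemma}

\begin{proof}
Each demand has a left and a right end. Sort the demands by their left ends. By the Erd\H{o}s-Szekeres theorem, there are $k$ of them with decreasing right ends, or $2k$ with increasing right ends. In the first case the $k$ demands are nested. List them from the inside out, and let $I_i$ be the interval spanned by the $i$-th one.

In the second case, split the $2k$ demands into consecutive groups. A group consists of the first remaining demand $p$ and all remaining demands whose left end precedes the right end of $p$. Within a group, all left ends precede all right ends. The right ends of the $j$-th group precede the first right end of the $(j+1)$-th group, and hence all left ends of the $(j+2)$-th group.

Keep $k$ demands that all belong to odd groups or all belong to even groups, and write them as $\{a_i,b_i\}$ with $a_i<b_i$ and $a_1<\cdots<a_k$. Let $b_i'$ be the first right end of a kept demand in the group of $\{a_i,b_i\}$. Then the windows $I_i=\{v\mid v\leq a_i\}\cup\{v\mid b_i'\leq v\leq b_i\}$ are as required.
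\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Apply Proposition~\ref{prop:balanced}, and assign each vertex to the highest node whose bag contains it. For a node $x$, let $V_x$ be the set of vertices assigned to $x$ or to a descendant of $x$. The set $N(V_x)$ lies in the bag of the parent of $x$, so $|N(V_x)|\leq3w+3$. Order $V(G)$ according to a preorder traversal of the tree.

Consider an interval of this order, and the two paths from the root to the nodes of its first and last vertex. For every subtree hanging off these paths, with root $x$, the set $V_x$ lies entirely inside or entirely outside the interval. Hence every window can be partitioned into $\Oh((w+1)\log n)$ \emph{blocks}, each of which is a single vertex or a set $V_x$. Fix such a partition for every window.

Regard a list of $i\leq k$ disjoint demands inside a window $I$ as a tuple of $2i$ vertices. Its \emph{$I$-signature} records the block containing each entry and, for each block that is not a single vertex, the type of the subtuple lying in that block. A signature is computable in \FPT-time in $k$ and $w$. For some computable functions $f',f''$, the number of $I$-signatures is at most $f'(k,w)(\log n)^{2k}\leq f''(k,w)\cdot n$. Applying Observation~\ref{obs:exchange} to one block after another gives the following.
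\begin{quote}
$(\star)$ Let $\bar p$ and $\bar p'$ be lists inside $I$ with the same $I$-signature, and let $\bar r$ be a list of demands disjoint from $I$. If $\bar p\,\bar r$ is routable, then so is $\bar p'\,\bar r$.
\end{quote}

The algorithm computes a family $\mathcal R(i,I)$ of lists for every $i\in[0,k]$ and every window $I$. The family $\mathcal R(0,I)$ contains only the empty list. For $i\geq1$, form all lists $\bar p\,p$ such that $\bar p\in\mathcal R(i-1,I')$ for some window $I'\subseteq I$ and $p$ is a demand contained in $I\setminus I'$. Put one of these lists into $\mathcal R(i,I)$ for each $I$-signature that occurs. Finally, test every list in every $\mathcal R(k,I)$ using Proposition~\ref{prop:rs}. If one is routable, output its paths, and otherwise report that $\nu(G,\D)<2k^2$. There are $\Oh(n^4)$ windows, so the running time is as claimed.

Suppose that $\nu(G,\D)\geq2k^2$. By Lemma~\ref{lem:narrow}, there is a routable narrow list $p_1,\ldots,p_k$, with windows $I_0,\ldots,I_k$. We show by induction on $i$ that some $\bar p\in\mathcal R(i,I_i)$ makes $\bar p\,p_{i+1}\cdots p_k$ routable. This is clear for $i=0$. If $\bar p$ works for $i-1$, then $\bar p\,p_i$ is among the lists formed for $(i,I_i)$. The demands $p_{i+1},\ldots,p_k$ are disjoint from $I_i$, so by $(\star)$ the kept list with the same $I_i$-signature works for $i$. For $i=k$ we conclude that the algorithm finds a routable list.
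\end{proof}

\section{The general algorithm}\label{sec:general}

Subsection~\ref{sec:unbreakable} solves instances whose terminal set is unbreakable. Subsection~\ref{sec:algorithm} reduces arbitrary instances to these, and Subsection~\ref{sec:correctness} proves the reduction correct.

\subsection{Unbreakable sets of terminals}\label{sec:unbreakable}

\begin{lemma}\label{lem:unbreakable}
There is an algorithm as follows.\smallskip

\noindent{\tt Route-Unbreakable}$(G,\D,k,q)$\\
\textbf{Input:} An instance $(G,\D)$ whose set of terminals is $(q,82k)$-unbreakable in $G$.\\
\textbf{Output:} Either $k$ disjoint valid paths, or a correct report that $\nu(G,\D)<2k^2$.\smallskip

\noindent The algorithm runs in \FPT-time in $k$ and $q$.
\end{lemma}

\begin{proof}
We use the constants
\begin{align*}
\ell&=2k^2, & N&=f_6(k,q), & \rho&=N+2k, & t&=N^2+\rho^2+N+f_4(2N),\\
a&=f_2(t), & x&=f_5(t+N,a+N,\ell+N), & r&=f_3(2N,x,k).
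\end{align*}
The algorithm maintains an induced subgraph $G'$ of $G$, initially $G$ itself, with $\nu(G')\geq\min\{\nu(G),\ell\}$. An iteration either solves the problem on $G'$ directly, or ends in one of two cases.

\smallskip
\noindent[\emph{Routing case}]. We have $N$ demands that are $k$-spread in $G'$. They are then $k$-spread in $G$, where their terminals are unbreakable. By Lemma~\ref{lem:spread}, $k$ of them are routable in $G$. We try all choices using Proposition~\ref{prop:rs}, output the paths, and stop.

\smallskip
\noindent[\emph{Irrelevant vertex case}]. We have a quiet pair $(C,Z)$ of $G'$ with $|Z|<N$, and a vertex $v$ that is $(C,\ell+N)$-irrelevant in $G'_{C,Z}$. We replace $G'$ by $G'\setminus v$ and start a new iteration. Lemma~\ref{lem:quiet} shows that the invariant is preserved.

\smallskip
An iteration begins by testing whether $K_t$ is a minor of $G'$. If so, it performs Step 1, and otherwise Step 2.

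\paragraph{Step 1.}
Let $X_1,\ldots,X_t$ be a model of $K_t$ in $G'$. Form $\hat G$ by adding to $G'$, for every terminal $z$ of $G'$, a new vertex $z^*$ adjacent to all partners of $z$. Let $Q$ be the set of new vertices. For $J\subseteq[t]$, let $\lambda(J)$ be the size of a largest fan in $\hat G$ from $Q$ to the gates $X_i$, $i\in J$. We may assume that each path of a fan contains only one vertex of $Q$.

Start with $J=[t]$. While $\lambda(J)<N$, take a largest fan for $J$, and let $J'$ be $J$ without the indices of the gates in which this fan ends. If $\lambda(J')>\lambda(J)$, replace $J$ by $J'$, and otherwise stop. There are at most $N$ rounds, each removing fewer than $N$ indices, so all sets considered have at least $t-N^2$ elements.

Suppose that we reach $\lambda(J)\geq N$. Take a fan with $N$ paths, starting at $t_1^*,\ldots,t_N^*$, and let $s_i$ be the second vertex of the $i$-th path. Then $\{s_i,t_i\}$ is a demand and the $t_i$ are distinct. Add each path, without its first vertex, to the gate in which it ends. We obtain a model in $G'$ of a clique on $|J|\geq\rho^2$ vertices, with the $s_i$ in distinct branch sets. Any $\rho^2$ of its branch sets, in any arrangement, form a model of the $(\rho\times\rho)$-grid, and this grid has at least $N$ cells that are $k$-deep. So the demands are $k$-spread, and we are in the routing case.

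Suppose instead that we stop with $\lambda(J')\leq\lambda(J)<N$. Let $S$ be a cut for $J'$ with $|S|\leq\lambda(J)$, and choose $i_0\in J'$ with $X_{i_0}\notin S$. Each of the $\lambda(J)$ paths of the fan for $J$, together with its gate, forms a connected set. This set contains a vertex of $Q$, avoids all gates of $J'$, and is adjacent to $X_{i_0}$. It must therefore contain one of the vertices of $S$. These $\lambda(J)$ sets are disjoint, so $S$ consists of vertices only.

Let $Z=\{z\mid z^*\in S\}$, and let $C_0$ be the vertex set of the component of $G'\setminus S$ that contains the gates of $J'$. No vertex of $Q\setminus S$ has a neighbor in $C_0$, since $S$ is a cut. Hence $(C,Z)$ is quiet for $C=C_0\setminus Z$. In $G'_{C,Z}$, the set $C$ has at most $|S|+|Z|<2N$ neighbors, and it contains at least $|J'|-N\geq f_4(2N)$ of the sets $X_i$. Proposition~\ref{prop:clique} puts us in the irrelevant vertex case.

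\paragraph{Step 2.}
Now $G'$ is $K_t$-minor-free, and we apply Proposition~\ref{prop:flat} with height $r$. If it returns a tree decomposition, we run the algorithm of Theorem~\ref{thm:tw} on $G'$ and return its answer. A report that $\nu(G')<\ell$ implies $\nu(G)<\ell$ by the invariant.

Otherwise we have a set $A$ with $|A|\leq a$ and a regular flatness pair of $G'\setminus A$ of height $r$. Proposition~\ref{prop:packing} gives a grid model and $2N$ regular flatness pairs of $G'\setminus A$ of height $x$, with pairwise disjoint compasses. Start with $Z=\emptyset$, and examine the compasses one at a time for as long as $|Z|<N$. Let $C$ be the vertex set of the current compass.
\begin{itemize}
\item If $C$ meets $Z$, skip it.
\item Otherwise, if $G'$ has a demand $\{s,s'\}$ with $s\in C$ and $s'\notin Z$, select this demand and add $s'$ to $Z$.
\item Otherwise $(C,Z)$ is quiet, and we stop the examination.
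\end{itemize}
Each vertex of $Z$ causes at most one skip, so we do not run out of compasses. If $|Z|$ reaches $N$, then the selected demands are $k$-spread by the two properties in Proposition~\ref{prop:packing}. This is the routing case.

Suppose that we stop at a quiet pair $(C,Z)$. Let $A^\star=A\cup\{z^*\mid z\in Z\}$. The graph $G'_{C,Z}$ is $K_{t+N}$-minor-free, we have $|A^\star|\leq a+N$, and $G'_{C,Z}\setminus A^\star=G'\setminus A$. We may therefore call {\tt Irrelevant-In-Wall} on $G'_{C,Z}$, with apex set $A^\star$, parameters $t+N$, $a+N$, $\ell+N$, and the current flatness pair. This is the irrelevant vertex case.

\medskip
There are at most $n+1$ iterations, and each takes \FPT-time in $k$ and $q$.
\end{proof}

\subsection{The algorithm}\label{sec:algorithm}

We describe the algorithm {\tt Route}$(G,\D,k)$ of Theorem~\ref{thm:main}. For $k=1$, it checks whether some component of $G$ contains a demand. For $k\geq2$, set
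\[
c=82k \qquad\text{and}\qquad q=3c+2^{c+1}.
\]

\paragraph{Step 1.}
Compute the tree decomposition of Proposition~\ref{prop:unbreakable} for $c$. Suppose that some edge of the tree defines a separation $(X,Y)$ such that both $G_1=G[X\setminus Y]$ and $G_2=G[Y\setminus X]$ contain a valid path. Call {\tt Route} on $G_1$ and on $G_2$, with each of the targets $1,\ldots,k-1$. Let $k_i\geq1$ be the largest number of paths found in $G_i$. If $k_1+k_2\geq k$, output $k$ of these paths. Otherwise report that $\nu(G,\D)<328k^3$.

If there is no such edge, direct every edge of the tree away from a side whose interior ($X\setminus Y$ or $Y\setminus X$) contains no valid path. Let $B$ be the bag of a node with no outgoing edge, and go to Step 2. Every component of $G\setminus B$ has at most $c$ neighbors and contains no valid path.

\paragraph{Step 2.}
A \emph{cluster} is the union of all components of $G\setminus B$ that have a given neighborhood. The clusters partition $V(G)\setminus B$, and each has at most $c$ neighbors. The number of possible types of tuples with one or two entries in a cluster is bounded by a computable function of $c$.

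An \emph{assignment} $\phi$ gives every cluster one such type. Using Proposition~\ref{prop:universal}, construct a family of assignments that contains an extension of every partial assignment on at most $4k^2$ clusters. For each $\phi$ in the family, define a set of demands $\D_\phi$ on the same graph $G$ as follows.
\begin{itemize}
\item Set $\pi(u)=u$ for every $u\in B$.
\item If $\phi(C)$ is the type of some single vertex of the cluster $C$, fix one such vertex $u_C$. Set $\pi(u)=u_C$ for every vertex $u\in C$ of this type.
\item For every demand $\{s,t\}\in\D$ such that $\pi(s)$ and $\pi(t)$ are defined and $s,t$ do not lie in a common cluster, put $\{\pi(s),\pi(t)\}$ into $\D_\phi$.
\item If $\phi(C)$ is the type of a pair $(s,t)$ for some demand $\{s,t\}\in\D$ contained in $C$, put one such demand into $\D_\phi$.
\end{itemize}
Thus every cluster contains at most two terminals of $\D_\phi$.

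\paragraph{Step 3.}
For every $\phi$ in the family, call {\tt Route-Unbreakable}$(G,\D_\phi,k,q)$. If some call returns $k$ paths, replace each of their $k$ demands by a demand of $\D$ that gave rise to it. Route these using Proposition~\ref{prop:rs}, and output the paths. If no call returns paths, report that $\nu(G,\D)<328k^3$.

\medskip
The recursion in Step 1 has depth less than $k$ and makes fewer than $2k$ calls at each node. Everything else takes \FPT-time in $k$. The whole algorithm therefore runs in \FPT-time in $k$.

\subsection{Correctness of the algorithm}\label{sec:correctness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $k$. The case $k=1$ is clear, so let $k\geq2$.

\smallskip
\noindent\emph{The report in Step 1 is correct.} If $k_1+k_2<k$, then $k\geq3$ and $k_i+1\leq k-1$. The call on $G_i$ with target $k_i+1$ failed, so $\nu(G_i)<328(k_i+1)^3$. At most $c$ paths of a linkage meet $X\cap Y$. The numbers $k_1+1$ and $k_2+1$ are at least $2$ and have sum at most $k+1$. By convexity,
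\[
\nu(G)<328\big((k_1+1)^3+(k_2+1)^3\big)+c\leq328\big((k-1)^3+8\big)+82k\leq328k^3 .
\]

\smallskip
\noindent\emph{The calls in Step 3 are legal.} Let $T$ be the set of terminals of $\D_\phi$, and let $(X,Y)$ be a separation of $G$ of order at most $c$. Since $B$ is $(c,c)$-unbreakable, we may assume that $|X\cap B|\leq c$. Consider a vertex of $(T\cap X)\setminus B$, and the component $K$ of $G\setminus B$ containing it. If $K$ meets $X\cap Y$, then it is one of at most $c$ components. Otherwise $K\subseteq X\setminus Y$, so $N(K)\subseteq X\cap B$, and $K$ lies in one of at most $2^c$ clusters. Each cluster contains at most two vertices of $T$. Hence $|T\cap X|\leq c+2(c+2^c)=q$, and $T$ is $(q,c)$-unbreakable.

\smallskip
\noindent\emph{The demands selected in Step 3 are routable.} Consider the linkage returned for $\D_\phi$. A cluster $C$ that contains ends of this linkage contains either the two ends of one original demand, or the single end $u_C$. In the second case the selected demand of $\D$ has an end in $C$ with the same type as $u_C$. Observation~\ref{obs:exchange}, applied to these clusters one at a time, gives a linkage for the selected demands.

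\smallskip
\noindent\emph{The report in Step 3 is correct.} Suppose that there are $328k^3=4ck^2$ disjoint valid paths. Each of them meets $B$, so a path with an end in a cluster $C$ passes through $N(C)$. Hence at most $c$ of the paths have an end in any given cluster, and each path shares such a cluster with at most $2(c-1)$ others. Choosing greedily, we obtain $2k^2$ of the paths such that no cluster contains ends of two of them.

At most $4k^2$ clusters contain ends of these paths. Some $\phi$ in our family assigns to each of them the type of the end, or of the pair of ends, that it contains. In each such cluster, Observation~\ref{obs:exchange} replaces this end or pair by the representative chosen in Step 2. We obtain $2k^2$ disjoint paths that are valid for $\D_\phi$. By Lemma~\ref{lem:unbreakable}, the call for $\phi$ returns $k$ paths, so no report is made.
\end{proof}

\section{Algorithms for variants of \MDP}\label{sec:variants}

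\paragraph{Edge-disjoint paths.}
In this variant the demands form a list, each entry may be routed once, and the paths need only be edge-disjoint. For every entry, attach a new pendant edge to each of its two ends. In the line graph of the resulting graph, let these two edges form a demand. A set of entries can be routed by edge-disjoint paths if and only if the corresponding demands are routable in the line graph. Theorem~\ref{thm:main} gives the following.

\begin{corollary}
Given a graph, a list of demands, and an integer $k$, one can in \FPT-time in $k$ either route $k$ demands by edge-disjoint paths or correctly report that the optimum is less than $328k^3$.
\end{corollary}

\paragraph{Polynomial time.}
A standard argument (see~\cite{GG}) removes the parameter from the running time.

\begin{corollary}
There are a nondecreasing unbounded function $\gamma$ and a polynomial-time algorithm that finds at least $\gamma(\nu(G,\D))$ disjoint valid paths in every instance $(G,\D)$.
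\end{corollary}

\begin{proof}
Let {\tt Route} take at most $f(k)\cdot n^d$ steps, where $f$ is increasing and $f(k)\geq328k^3$. Run it for $n^{d+1}$ steps with each target $k\leq n$, and return the best solution found. If $f(k)\leq\nu(G,\D)$, then $f(k)\leq n$, so the run with target $k$ finishes and outputs $k$ paths. We may thus let $\gamma(\nu)$ be the largest $k$ with $f(k)\leq\nu$, or $0$ if there is none.
\end{proof}

\section{Discussion and concluding remarks}\label{sec:conclusion}

\paragraph{The approximation ratio.}
The bound $\Oh(k^3)$ arises from two losses. Allowing only one path to end in each cluster costs a factor $\Oh(k)$, and passing to a narrow list costs a square root. The deletion of irrelevant vertices loses nothing. Can the first loss be avoided, so that $\Oh(k^2)$ suffices in all graphs? We also do not know whether a constant factor is achievable in \FPT-time. In acyclic digraphs it is not, unless $\FPT=\textsf{W}[1]$~\cite{W}.

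\paragraph{The parametric dependence.}
The function $f$ of Theorem~\ref{thm:main} is computable but very large. It inherits the bounds on linkages and on homogeneous walls behind Proposition~\ref{prop:irrelevant}, and both have recently been improved~\cite{CGKTW,GSW}. The number of spread demands required by Lemma~\ref{lem:spread} is also exponential. It would be interesting to obtain a polynomial $g$ together with a running time of $2^{{\sf poly}(k)}\cdot n^{\Oh(1)}$.

\end{document}
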